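\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Cr}{\mathcal{C}_r}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Res}{\mathsf{R}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Dr}{\mathsf{D}_\rho}
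\newcommand{\ub}{\bar u}
\newcommand{\Lb}{\underline{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

\title{Strong cosmic censorship and generic ODE-type blow-up surfaces\\ for focusing nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the boundary of the maximal development of smooth data for the focusing power wave equation in at most three space dimensions, with no assumption of symmetry, size or sign. For every power $p>2$, including the energy critical and supercritical ones, we prove that a generic solution is either global, or its \emph{entire} boundary is spacelike and of ODE type outside a closed set of measure zero. Generic developments therefore have no Cauchy horizons and no null singular hypersurfaces, and they cannot be extended even as weak solutions. For positive solutions and any $p>1$, the exceptional set generically has vanishing $(n-1)$-dimensional measure.

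Both results follow from a dichotomy which holds at every boundary point of every solution: either the point lies on a spacelike ODE blow-up surface, or the blow-up time there depends on the data in an exceptional way.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns large solutions of the focusing nonlinear wave equation
\begin{equation}\label{eq:main}
\Box u\coloneqq(\partial_t^2-\Delta)u=f(u)\coloneqq|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}=(\phi_0,\phi_1),
\end{equation}
with smooth real data on $\R^n$, $n\le3$. The data have a maximal future development $\D=\{0\le t<T(x)\}$, where either $T\equiv\infty$ or $T$ is finite and $1$-Lipschitz. In the second case we write $\Sigma$ for the graph of $T$. The simplest singular solutions are the boosts of the solution of $u''=u^p$,
\begin{equation}\label{eq:model}
u=c_p(1-|\mathbf v|^2)^{\frac1{p-1}}(T_0+\mathbf v\cdot x-t)^{-\alpha},\qquad \alpha=\frac2{p-1},\quad c_p^{p-1}=\alpha(\alpha+1),\quad|\mathbf v|<1.
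\end{equation}

Kadar and Li \cite{KL} recently gave a complete local theory of the spacelike singularities modelled on \eqref{eq:model}. They also discuss what else $\Sigma$ might contain: characteristic points, Cauchy horizons issuing from locally naked singularities, and stronger null singularities. This leaves a global question. For data which are not close to any known solution, how much of $\Sigma$ does the local theory describe? Our first result says that, generically, it describes almost all of it.

\begin{theorem}[Rough version of Theorem \ref{thm:generic} and Corollary \ref{cor:scc}]\label{thm:rough1}
Let $n\le3$ and $p>2$. For generic smooth data, either the solution is global, or there is a closed set $\Z\subset\R^n$ of measure zero away from which $\Sigma$ is spacelike and $u$ has ODE type blow-up. In particular, $\Sigma$ contains no piece of a null hypersurface, and $u$ cannot be extended across any point of $\Sigma$ as a weak solution.
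\end{theorem}

Here ``generic'' holds both in the sense of Baire category and for almost every member of a one-parameter family through any given datum. Theorem \ref{thm:rough1} is the analogue for \eqref{eq:main} of strong cosmic censorship, in the form which asserts that generic singularities are spacelike. For positive solutions we can say more.

\begin{theorem}[Rough version of Theorem \ref{thm:positive}]
Let $n\le3$ and $p>1$. For a generic positive solution which is not global, $\Sigma$ is smooth, spacelike and of ODE type away from a closed set $\Z$ with $\Hm^{n-1}(\Z)=0$.
\end{theorem}

\subsection{Background on focusing semilinear waves}

We only discuss work on the structure of $\Sigma$, and refer to \cite{Ali,KL,Zaa} for wider surveys.

The first regularity theorem is due to Caffarelli and Friedman \cite{CF85,CF86}. For $n\le3$ they proved that $\Sigma$ is $C^1$ and spacelike, under conditions on the data which make $u$ positive and increasing in a cone of directions wider than the light cone. Their work is the closest to ours in method. Like them, and like Keller \cite{Kel} and John \cite{Joh}, we rely on the positivity of the fundamental solution. The use of barriers for derivatives of $u$, and of one-sided bounds on its second derivatives, also comes from \cite{CF86}. The difference is that we assume neither positivity nor monotonicity, and that we have to prove that $\Sigma$ is not null.

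For general data, the known results come from a Lyapunov functional in similarity variables, which is available up to the conformal power $p=1+\frac4{n-1}$. In this range Merle and Zaag determined the blow-up rate \cite{MZ03,MZ05}. For $n=1$ they showed that $\Sigma$ is $C^1$ and of ODE type outside a discrete set \cite{MZ08,MZ12}, so Theorem \ref{thm:rough1} is new only for $n=2,3$. For $n\ge2$ and subconformal $p$, they proved that the set of ODE points is open and stable \cite{MZ15}, with no statement about its size. Above the conformal power there are upper bounds on the rate when $p$ is energy subcritical \cite{HZ,KSV}; see also the conditional result \cite{Kaa}.

The theory near \eqref{eq:model} covers all powers. It includes the stability of a blow-up point \cite{DS,Ost}, the construction of solutions with a prescribed spacelike surface \cite{CMZ,KL}, and the stability and smoothness of that surface \cite{KL}. The radial numerics of Bizo\'n, Chmaj and Tabor \cite{BCT} suggest that this behaviour is generic.

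It is not universal. For $n=3$ there is type II blow-up when $p=5$ \cite{KST}, and there are nontrivial self-similar solutions for supercritical powers \cite{BMW,DD}. The Cauchy horizons produced by isolated singularities are studied by Kadar and Kehrberger \cite{KK}. Our proof does not require a classification of such singularities.

\subsection{Related equations}

Christodoulou \cite{Chr} removed the naked singularities of the spherically symmetric Einstein--scalar field system by placing each exceptional datum in a one-parameter family. Our notion of genericity is similar, with a null set of exceptional parameters. We use ordered families, as is done for free boundary problems, notably by Figalli, Ros-Oton and Serra \cite{FRS}. Extracting an a priori bound from the differentiability of a monotone function of the parameter is Struwe's monotonicity trick \cite{Str}.

\subsection{Ideas of the proof}

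Add to the data $\eps$ times those of a positive free wave, and call the solution $u_\eps$. For the ODE $u''=u^p$, the blow-up time is a smooth function of $\eps$, and $\partial_\eps u$ is comparable to $\partial_tu$ near the singularity. We prove a converse for the PDE: if $T_\eps(x)$ decreases at most linearly in $\eps$, then the singularity over $x$ is of ODE type. Since $\eps\mapsto T_\eps(x)$ first increases and then decreases, it is differentiable almost everywhere, and Fubini's theorem concludes. No assumption on the shape of $\Sigma$ is allowed in this converse, because null pieces are what we want to exclude.

\paragraph{From lifespan to monotonicity:}
Suppose first that $u>0$. If $u_\delta$ exists up to time $T(x)-\rho$ at $x$, then its time translate $U=u_\delta(t-\rho,\cdot)$ is bounded near the singular point of $u$. By convexity of $f$, the difference $U-u$ is a supersolution of the linearised equation. This gives
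\[
(\delta-C\rho^2)\,\partial_\eps u-\rho\,\partial_tu\le U-u .
\]
A single pair with $\delta\gg\rho^2$ thus yields $\partial_\eps u\lesssim\partial_tu+C$.

\paragraph{Excluding null singularities:}
Convexity also bounds the Hessian of $u$ from below by $-C\partial_\eps u$. For a pair of opposite null directions we obtain $L\Lb u\ge u^p-C\partial_tu-C$. We integrate this inequality along null rays and feed the result into barrier arguments. This shows that the gradient of $u$ is uniformly timelike, and gives the ODE rate. A Harnack inequality then gives the profile.

\paragraph{Solutions that change sign:}
Except for one value of $\eps$ for each $x$, the solution is bounded on one side near the singular point, say from below. However, $f$ is concave where $u<0$, and derivatives of $u$ may be large there. In three dimensions the resulting error is not controlled by the favourable terms, because of the strong Huygens principle.

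We use a commutator with the coordinate functions to add a large constant potential to the linearised operator. This creates a tail inside the light cone, which absorbs the error. The assumption on the lifespan then shows that the added potential does not change the growth of solutions. We conclude that $u\to+\infty$ at the singular point, and the positive case applies.

\subsection{Precise statements}

Throughout, $\tau=T(x)-t$.

\begin{definition}\label{def:regular}
A point $(T(x_0),x_0)\in\Sigma$ is \emph{regular} if there is a neighbourhood of $x_0$ on which $T$ is $C^1$ with $|\nabla T|<1$, and on which, for one choice of sign and uniformly as $\tau\downarrow0$,
\begin{equation}\label{eq:regular}
\big(\tau^\alpha u,\ \tau^{\alpha+1}\partial_tu\big)\longrightarrow\pm c_p\big(1-|\nabla T(x)|^2\big)^{\frac1{p-1}}\,(1,\alpha).
\end{equation}
We write $\Z\subset\R^n$ for the closed set of $x_0$ for which this fails. If $T\equiv\infty$ we set $\Z=\emptyset$.
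\end{definition}

Fix a smooth solution $g$ of $\Box g=0$ on $\R^{1+n}$ which is positive for $t\ge0$. One may take $g=1$. To preserve finite energy, one may take the wave with data $(0,e^{-|x|^2})$ at $t=-1$. We denote by $u_\eps$, $\D_\eps$, $T_\eps$, $\Sigma_\eps$, $\Z_\eps$ the objects associated with the data
\[
(\phi_0,\phi_1)+\eps\,(g,\partial_tg)|_{t=0},
\]
and we omit the subscript when $\eps=0$.

\begin{theorem}\label{thm:generic}
Let $n\le3$ and $p>2$.
\begin{enumerate}[(a)]
\item For all smooth data, $\Z_\eps$ has Lebesgue measure zero for almost every $\eps\in\R$.
\item The data for which $\Z$ has measure zero form a residual subset of $C^\infty\times C^\infty$. The same holds in $H^\infty\times H^\infty$ and in the Schwartz class.
\item If $p$ is an odd integer, then $T$ is $C^\infty$ on $\R^n\setminus\Z$ for every solution which is not global.
\end{enumerate}
\end{theorem}

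\begin{cor}[Strong cosmic censorship]\label{cor:scc}
For the generic data of Theorem \ref{thm:generic}, $\Sigma$ contains no open piece of a null hypersurface, and $u\notin L^p(O\cap\D)$ for every open set $O$ which meets $\Sigma$. Hence $u$ has no extension to such a set as a distributional solution.
\end{cor}

\begin{theorem}\label{thm:positive}
Let $n\le3$ and $p>1$, and suppose that $u\ge0$ on $\D$. Then $\Hm^{n-1}(\Z_\eps)=0$ for almost every $\eps>0$. The set of $\eps>0$ for which $\Z_\eps$ has positive Lebesgue measure has Hausdorff dimension at most $1/2$. For each $\eps>0$ with $T_\eps<\infty$, the function $T_\eps$ is $C^\infty$ outside $\Z_\eps$.
\end{theorem}

Both theorems rest on the following result, in which the data are arbitrary.

\begin{theorem}\label{thm:dichotomy}
Let $n\le3$ and $x\in\Z$.
\begin{enumerate}[(a)]
\item If $p>2$, then either $T_\eps(x)<T(x)$ for all $\eps\ne0$, or
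$\displaystyle\limsup_{\eps\to0}\frac{T(x)-T_\eps(x)}{|\eps|}=\infty$.
\item If $p>1$ and $u>0$ on $\D$, then $T_\eps(x)\le T(x)-c\sqrt\eps$ for some $c>0$ and all small $\eps>0$.
\end{enumerate}
\end{theorem}

\begin{remark}[The exceptional set]\label{rem:sharp}
The set $\Z$ cannot be removed from Theorem \ref{thm:generic}. Take data which agree with those of \eqref{eq:model} on one large ball, and with their negatives on another. By Lemma \ref{lem:stable}, all nearby data produce regular points of both signs. Then $\Z$ disconnects $\R^n$, so $\Hm^{n-1}(\Z)>0$ on an open set of data.
\end{remark}

\begin{remark}[Smoothness]
When $u$ changes sign and $p$ is not an odd integer, $u$ itself need not be smooth. This is why Definition \ref{def:regular} only asks for $T\in C^1$. The passage from $C^1$ to $C^\infty$ is the only step which uses the stability theorem of \cite{KL}. Everything else is proved here from standard local theory.
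\end{remark}

\subsection{Outlook and overview}

\paragraph{Size of the exceptional set:}
For solutions that change sign we only obtain measure zero, and we need $p>2$. Remark \ref{rem:sharp} and Theorem \ref{thm:positive} suggest the following.

\begin{conjecture}
For $n\le3$, $p>1$ and generic data, $\Z$ has locally finite $\Hm^{n-1}$ measure.
\end{conjecture}

\paragraph{Higher dimensions:}
For $n\ge4$ the fundamental solution is not positive, and our method gives no information.

\paragraph{Overview:}
Section \ref{sec:setup} collects the comparison principles. Section \ref{sec:monotone} shows that a monotonicity inequality implies regularity. Section \ref{sec:instability} derives that inequality from a bound on the lifespan, and proves Theorem \ref{thm:dichotomy}. Section \ref{sec:generic} contains the genericity arguments.

\section{Geometric and Analytic Setup}\label{sec:setup}

A solution in dimension $n<3$ is a solution in dimension $3$ which does not depend on the remaining variables, with the same function $T$ and the same regular points. We therefore take $n=3$ until Section \ref{sec:measure}.

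We write $X=(t,x)$, $e_0=(1,0)$, $\partial=(\partial_t,\nabla)$ and $v_\pm=\max(\pm v,0)$. For $E\in\R^{1+3}$ we put $v_E=E\cdot\partial v$. The closed and open backward light cones of $X$ in $\{t\ge0\}$ are $J^-(X)$ and $I^-(X)$. A \emph{past set} is a relatively open subset of $\{t\ge0\}$ which contains $J^-(X)$ for each of its points $X$. Constants may depend on $p$, $g$, the solution and the bounded region under consideration. We write $a\approx b$ if $a\lesssim b\lesssim a$.

\subsection{The linear equation}

Let $\dd\omega$ be the uniform probability measure on $\mathbb S^2$. The free wave with data $(a,b)$ is
\begin{equation}\label{eq:kirchhoff}
\int\big(a+t\,\omega\cdot\nabla a+tb\big)(x+t\omega)\dd\omega .
\end{equation}
We call it $\W(t)b$ when $a=0$. The Duhamel operator
\[
\G H(t,x)=\int_0^t s\int H(t-s,x+s\omega)\dd\omega\dd s
\]
preserves positivity. For continuous functions on a past set, $\Box v=H$ will mean that $v-\G H$ is a free wave with data in $C^1(\R^3)\times C^0(\R^3)$. This is the distributional form of the Cauchy problem, so the Leibniz rule applies. On a bounded past set it implies $v=\G H+O(1)$.

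Let $V\ge0$ be locally bounded on a past set. The series $\Res_V=\sum_{j\ge0}(\G V)^j$ converges locally uniformly on locally bounded functions, preserves positivity, and inverts $1-\G V$. Hence
\begin{equation}\label{eq:comparison}
v\ge a+\G(Vv)\quad\Longrightarrow\quad v\ge\Res_Va .
\end{equation}

We also use the time shifts $\Sh_sv=v(\cdot-se_0)$ and the time integral $\I v=\int_0^\infty\Sh_sv\dd s$. Unless stated otherwise, functions are extended by zero to $t<0$. These operators commute with $\G$. The fundamental solution of $\Box^2$ is constant inside the light cone, and we have
\begin{equation}\label{eq:kernels}
\G^2H(X)=\frac1{8\pi}\int_{J^-(X)}H,\qquad \I\G H(X)=\frac1{4\pi}\int_{J^-(X)}\frac{H(s,y)}{|x-y|}\dd s\dd y .
\end{equation}
Consequently, if $H\ge0$ is supported in $\{t\ge t_0-h\}$, then
\begin{equation}\label{eq:tail}
\G^2H\le h\,\I\G H\qquad\text{on }\{t\le t_0\}.
\end{equation}

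\subsection{The maximal development}

Let $f_M$ be a nondecreasing, globally Lipschitz function which is as smooth as $f$ and equals $f$ on $[-M,M]$. The equation $\Box u^{(M)}=f_M(u^{(M)})$ has a unique global solution with the given data. Then $\D$ is the set of $X$ such that $|u^{(M)}|<M$ on $J^-(X)$ for some $M$, and $u=u^{(M)}$ there.

We use the following standard consequences of the iteration scheme. The set $\D$ is a past set. A compact subset of $\D$ remains in the development of nearby data, and on it the solution depends continuously on the data in $C^1$. The function $u_\eps(X)$ is $C^1$ in $(\eps,X)$. If $p>2$, then $u\in C^2$ and the equation may be differentiated twice. If $p$ is an odd integer or $u>0$, then $u\in C^\infty$. Finally, by uniqueness and the continuity of $u^{(M)}$,
\begin{equation}\label{eq:continuation}
I^-(X)\subset\D\ \text{ and }\ \sup_{I^-(X)}|u|<\infty\quad\Longrightarrow\quad X\in\D .
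\end{equation}

\begin{lemma}\label{lem:order}
Let $\eps_1<\eps<\eps_2$.
\begin{enumerate}[(a)]
\item We have $u_{\eps_2}-u_{\eps_1}\ge(\eps_2-\eps_1)g$ on $\D_{\eps_1}\cap\D_{\eps_2}$, and this set is contained in $\D_\eps$.
\item We have $|\partial u_\eps|\le C\partial_\eps u_\eps$ on $\D_\eps$, with $C$ uniform on bounded sets of $(\eps,X)$.
\item If $I^-(X)\subset\D_{\eps_1}\cap\D_{\eps_2}$, then $X\in\D_\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference of two truncated solutions solves a linear equation with a nonnegative potential. So \eqref{eq:comparison} gives the inequality in (a) for $u^{(M)}$, and both claims in (a) follow. The functions $\partial u_\eps$ and $\partial_\eps u_\eps$ solve $\Box v=f'(u_\eps)v$. The free wave of the first is locally bounded, and that of the second is $g>0$. This gives (b).

For (c), let $\eta>0$ be small and integrate (b) along segments in the $(\eps,t)$ plane. We obtain
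\[
u_{\eps_1}(Y-\eta e_0)\le u_\eps(Y)\le u_{\eps_2}(Y-\eta e_0)\qquad\text{for }Y\in I^-(X)\cap\{t\ge\eta\}.
\]
The outer terms are bounded, since $J^-(X-\eta e_0)$ is a compact subset of $\D_{\eps_1}\cap\D_{\eps_2}$. For small $\eta$, $u_\eps$ is also bounded on $I^-(X)\cap\{t\le\eta\}$. Now apply \eqref{eq:continuation}.
\end{proof}

\begin{lemma}\label{lem:test}
If $u\ge-M$ solves the equation in a spacetime ball of radius $2r$, then the mean of $u_+^p$ over the concentric ball of radius $r$ is at most $C_p(r^{-p\alpha}+M^p)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff adapted to the two balls, and let $m=2p/(p-1)=p\alpha$. Then
\[
\int f(u)\zeta^m=\int u\,\Box(\zeta^m)\le Cr^{-2}\int|u|\zeta^{m-2}\le\frac12\int|u|^p\zeta^m+Cr^{4-p\alpha},
\]
and $f(u)\ge|u|^p-2M^p$.
\end{proof}

We call $X_1\in\Sigma$ a \emph{first point} if $J^-(X_1)\setminus\{X_1\}\subset\D$. This is a causal notion: $X_1$ need not minimise $T$, and it may be characteristic. By compactness, if $X_1$ is a first point and $O$ is an open neighbourhood of it, then $J^-(X_1+\eta e_0)\setminus O\subset\D$ for small $\eta>0$.

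\begin{lemma}\label{lem:first}
For each $X\in\Sigma$ there is a first point $X_1\in J^-(X)$. If $T$ has Lipschitz constant less than $1$ near $x$ or near $x_1$, then $X=X_1$. In particular, if $X_1$ is regular, so is $X$.
\end{lemma}

\begin{proof}
Let $X_1$ minimise $t$ on the compact set $J^-(X)\setminus\D\subset\Sigma$. If $X_1\ne X$, then the $1$-Lipschitz function $T$ has slope $1$ along the whole segment from $x_1$ to $x$.
\end{proof}

We will use the following construction twice. Suppose that $X_0=(T_0,x_0)\in\Sigma$ and that $T$ is $\theta$-Lipschitz near $x_0$, with $\theta<1$. Then $X_0$ is a first point. Fix $\kappa\in(0,1)$ with $\theta(1+\kappa)<1$ and put
\begin{equation}\label{eq:Cr}
\Cr=I^-(X_0+\kappa re_0).
\end{equation}
For small $s_0$ and all $r\ll s_0$, the set $\overline{\Cr}\cap\{t\le T_0-s_0\}$ lies in a compact subset of $\D$ independent of $r$, while
\begin{equation}\label{eq:nontangential}
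\tau\approx T_0-t\qquad\text{on }\overline{\Cr}\cap\{r\le T_0-t\le s_0\}.
\end{equation}

\subsection{The comparison function}

For a given solution $u$ we set, on $\D$,
\[
V=pu_+^{p-1},\qquad \Res=\Res_V,\qquad k=\Res1\ge1,\qquad F=f(u)-u_+^p=-u_-^p .
\]
The function $k$ plays the role of $\partial_\eps u$. On a region where $u\ge-M$, with $M\ge0$, we write $\ub=u+M+1\ge1$.

\begin{lemma}\label{lem:k}
Let $\Omega\subset\D$ be a bounded past set on which $u\ge-M$. Then $u=\G(u_+^p)+O(1)$ and $\ub\le\Res\ub\lesssim k$ on $\Omega$. If $y\ge0$ is locally bounded and $\G(y^p)\le y$ on a past subset of $\Omega$, then on that subset
\begin{equation}\label{eq:Ry}
\Res y\le2y+Ck,
\end{equation}
with $C$ independent of $y$ and of the subset.
\end{lemma}

\begin{proof}
Put $z=\G(u_+^p)$. Since $F$ is bounded, $u=z+O(1)$. Since $Vu=pu_+^p$, we get $(1-\G V)u=-(p-1)z+O(1)$. Applying $\Res$ gives $(p-1)\Res z\le Ck-u\lesssim k$, and hence $\Res\ub\lesssim k$. By Young's inequality $Vy\le\frac12y^p+Cu_+^p$, so $y\le2(1-\G V)y+Cz$. Applying $\Res$ gives \eqref{eq:Ry}.
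\end{proof}

\section{Regularity of monotone singularities}\label{sec:monotone}

In this section we prove the following criterion. We first show that the gradient of $u$ is timelike, then determine the rate, and finally study the surface.

\begin{prop}\label{prop:regular}
Assume that $p>2$, or that $p>1$ and $u>0$ on $\D$. Let $X_1$ be a first point near which $u\ge0$. Suppose that, for some $\eta,C_0>0$,
\begin{equation}\label{eq:monotone}
k\lesssim u_t+C_0\qquad\text{on }\Omega=\D\cap I^-(X_1+\eta e_0).
\end{equation}
Then $X_1$ is regular. If $u$ is smooth on $\D$, then $T$ is smooth near $x_1$.
\end{prop}

We decrease $\eta$ so that $\{u<0\}\cap\Omega$ lies in a compact subset of $\D$. Then $u\ge-M$ on $\Omega$ for some $M$, and $F$ is bounded there together with two derivatives. As $u_+^p$ is a convex function of $u$, we have
\begin{equation}\label{eq:linearised}
\Box u=\tfrac1pVu+O(1),\qquad\Box\partial u=V\partial u+O(1),\qquad\Box u_{EE}\ge Vu_{EE}-C|E|^2 .
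\end{equation}
By \eqref{eq:comparison} and \eqref{eq:monotone}, it follows that on $\Omega$
\begin{equation}\label{eq:basic}
|\partial u|\lesssim k,\qquad u_{EE}\ge-C|E|^2k,\qquad m\coloneqq u_t+C_0\approx k .
\end{equation}
We write $Q=u_t^2-|\nabla u|^2$. For $\omega\in\mathbb S^2$ we put $L=\partial_t+\omega\cdot\nabla$ and $\Lb=\partial_t-\omega\cdot\nabla$. If $\Delta_\perp$ is the Laplacian in the directions orthogonal to $\omega$, the equation reads
\begin{equation}\label{eq:null}
L\Lb u=f(u)+\Delta_\perp u .
\end{equation}

\subsection{The gradient is timelike}

\begin{lemma}\label{lem:null}
For $X\in\Omega$ and $Y\in J^-(X)$ we have $k(Y)\lesssim k(X)$. Moreover, on $\Omega$,
\begin{equation}\label{eq:nullbound}
u_t-|\nabla u|\ge c\,\frac{\ub^{p+1}}k-C\ub,\qquad Q\ge c\,\ub^{p+1}-C\ub k .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:basic} and \eqref{eq:null}, for every sufficiently large $C_1$ we have
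\[
L\Lb u\ge u_+^p-2C_1m,\qquad L^2u\ge-2C_1m .
\]
Adding these gives $Lm\ge-2C_1m$. Since $Y$ is joined to $X$ by a broken null path, the first claim follows.

Let $A=\Lb u+C_1\ub$. Using $2m=Lu+\Lb u+2C_0$, we find for large $C_1$ that
\[
LA+C_1A\ge u_+^p+C_1^2\ub-2C_1C_0\gtrsim\ub^p,
\]
and that $A\ge1$ at $t=0$. Integrating along the ray of $L$ which ends at $X$, we get $A(X)\gtrsim1+\int\ub^p$. Along the same ray $|L\ub|\lesssim k(X)$, so
\[
\ub^{p+1}(X)\lesssim1+\int\ub^p|L\ub|\lesssim k(X)A(X).
\]
Taking $\omega$ in the direction of $\nabla u(X)$ gives the first inequality in \eqref{eq:nullbound}. For the second, write $Q=(u_t-|\nabla u|)(m+|\nabla u|)+O(k)$ and note that $m+|\nabla u|\approx k$.
\end{proof}

For $\gamma>1$, choose $\Phi\in C^2([-M,\infty))$ with $\Phi,\Phi',\Phi''>0$ and $\Phi(s)=s^\gamma$ for $s\ge1$.

\begin{lemma}\label{lem:barrier}
Suppose that $Q\ge bu_+^{p+1}-C\ub k$ on $\Omega$. Then
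\begin{equation}\label{eq:barrier}
(\Box-V)\Phi(u)\ge\big[\gamma-p+b\gamma(\gamma-1)\big]u_+^{\gamma+p-1}-C\Phi'(u)k .
\end{equation}
If the bracket is nonnegative, then $k\lesssim\ub^\gamma$.
\end{lemma}

\begin{proof}
We have $\Box\Phi(u)=\Phi'(u)f(u)+\Phi''(u)Q$ and $\ub\,\Phi''(u)\lesssim\Phi'(u)$. This gives \eqref{eq:barrier} where $u\ge1$. Where $u\le1$ the remaining terms are bounded, and they are absorbed because $\Phi'(u)k\gtrsim1$.

Suppose that the bracket is nonnegative, and let $\Theta=e^{\lambda t}\Phi(u)$. Since $m\approx k$ and $\Phi'\lesssim\Phi$, for large $\lambda$ we have
\[
e^{-\lambda t}(\Box-V)\Theta\ge(2\lambda m-Ck)\Phi'(u)+\lambda^2\Phi(u)-2\lambda C_0\Phi'(u)\ge0 .
\]
The data of $\Theta$ are $a=\Phi(\phi_0)\gtrsim1$ and $\lambda a+\Phi'(\phi_0)\phi_1$. By \eqref{eq:kirchhoff}, its free wave is $\gtrsim1$ on $\Omega$ for large $\lambda$. So \eqref{eq:comparison} gives $\Theta\gtrsim k$.
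\end{proof}

\begin{lemma}\label{lem:timelike}
We have $u_t-|\nabla u|\ge ck-C$ on $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{eq:nullbound}, Lemma \ref{lem:barrier} applies with some $b>0$. Hence $k\lesssim\ub^\gamma$ for some $\gamma<p$ close to $p$. As $p+1-\gamma>1$, \eqref{eq:nullbound} now gives $\Lb u\ge u-C$, uniformly in $\omega$.

For $\mu\in(0,1]$ let $J=\Lb u-u-\mu k$. By \eqref{eq:linearised},
\[
J=\G H+O(1),\qquad H=V\big(J+(1-\tfrac1p)u\big),
\]
uniformly in $\mu$ and $\omega$. Given $R$, choose $\mu$ so small that $\mu k\le1$ on $\{u\le R\}$. On this set $J\ge-C$, and therefore $H\ge-C_2$, where $C_2$ does not depend on $R$. There is a constant $C_3$, also independent of $R$, such that $J(X)\ge-C_3$ whenever $X$ has $t=0$ or $H\ge-C_2$ on $J^-(X)$.

Take $R=2C_3p/(p-1)$. If $J\ge-2C_3$ on $J^-(X)$, then $H\ge0$ on $J^-(X)\cap\{u\ge R\}$, and so $J(X)\ge-C_3$. By continuity in time, $J\ge-C_3$ on $\Omega$. Thus $\Lb u\ge\mu k-C$ for all $\omega$.
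\end{proof}

Since $k\gtrsim\ub$, there are $R_0\ge1$ and $\theta<1$ such that
\begin{equation}\label{eq:cone}
u_t\approx k,\qquad|\nabla u|\le\theta u_t\qquad\text{on }\Omega\cap\{u\ge R_0\}.
\end{equation}

\subsection{The blow-up rate}

Let $q=\frac{p+1}2=1+\frac1\alpha$.

\begin{lemma}\label{lem:rate}
On $\Omega$ we have $Q\ge\frac2{p+1}u_+^{p+1}-C\ub k$ and $k\approx\ub^q$.
\end{lemma}

\begin{proof}
Where $u\le R_0$, the first claim follows from \eqref{eq:nullbound}. If $u(X)\ge R_0$, let $\mathbf v=-\nabla u(X)/u_t(X)$ and $N=\partial_t+\mathbf v\cdot\nabla$. Complete $(1-|\mathbf v|^2)^{-1/2}N$ to a Lorentz frame. Its vectors have bounded length because $|\mathbf v|\le\theta$. Writing the equation in this frame and using \eqref{eq:basic}, we get
\[
N^2u\ge(1-|\mathbf v|^2)u_+^p-Ck .
\]
By Lemma \ref{lem:timelike}, $Nu+C\ge0$ on $\Omega$. Multiply by $Nu+C$ and integrate along the line of $N$ which ends at $X$. Since $k\lesssim k(X)$ on this line, we obtain at $X$
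\[
\tfrac12(Nu)^2\ge\tfrac{1-|\mathbf v|^2}{p+1}\,u^{p+1}-C\ub k .
\]
At $X$ we also have $(Nu)^2=(1-|\mathbf v|^2)Q$, which proves the first claim.

The bracket in \eqref{eq:barrier} vanishes for $b=\frac2{p+1}$ and $\gamma=q$, so $k\lesssim\ub^q$. Conversely, \eqref{eq:nullbound} and $|\partial u|+\ub\lesssim k$ give $\ub^{p+1}\lesssim k^2$.
\end{proof}

By Lemma \ref{lem:timelike}, $u(X)\ge u(Y)-C$ whenever $X\in\Omega$ and $Y\in J^-(X)$. Together with \eqref{eq:continuation}, this shows that $u\to+\infty$ at every point of $\Sigma$ near $X_1$. By \eqref{eq:cone} and Lemma \ref{lem:rate}, $-\partial_t(u^{-1/\alpha})\approx1$ near $X_1$. Hence, near $X_1$,
\begin{equation}\label{eq:rates}
u\approx\tau^{-\alpha},\qquad u_t\approx k\approx\tau^{-\alpha-1},\qquad V\approx\tau^{-2}.
\end{equation}
For large $R$, the level set $\{u=R\}$ is a graph $t=T^{(R)}(x)$ over a fixed ball around $x_1$, with $\nabla T^{(R)}=-\nabla u/u_t$. These graphs converge uniformly to $\Sigma$, so $T$ is $\theta$-Lipschitz near $x_1$.

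\subsection{Regularity of the surface}

We compare derivatives of $u$ with the positive solution $k$, as in the boundary Harnack approach to free boundaries \cite{AC}.

\begin{lemma}\label{lem:harnack}
The quotient $\partial u/k$ has a limit at every point $X_0\in\Sigma$ near $X_1$.
\end{lemma}

\begin{proof}
Let $v$ be a component of $\partial u$, and let $l_-\le l_+$ be the lower and upper limits of $v/k$ at $X_0$. They are finite by \eqref{eq:basic}. For $\mu>0$, the functions
\[
\psi_\pm=\pm(l_\pm k-v)+\mu k
\]
are nonnegative near $X_0$ and satisfy $\psi_\pm=\G(V\psi_\pm)+O(1)$. In this proof, $c$ is independent of $\mu$ and $r$, and $C_\mu$ is independent of $r$.

With $\Cr$ as in \eqref{eq:Cr}, let $B_r=\Cr\cap\D\cap\{t>T_0-r\}$. For $\psi\in\{\psi_+,\psi_-,k\}$ define, on $B_r$,
\[
\psi^{\rm in}=\psi-\G(\one_{t>T_0-r}V\psi)=\G(\one_{t\le T_0-r}V\psi)+O(1).
\]
By \eqref{eq:nontangential} and \eqref{eq:rates}, $k^{\rm in}\lesssim1+\int_r^\infty s\cdot s^{-\alpha-3}\dd s\lesssim r^{-\alpha-1}$.

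Consider the box $A=\{|T_0-10r-t|\le r,\ |x-x_0|\le r\}$ and the slab $A'=\{r\le T_0-t\le11r\}$. Since $\psi_++\psi_-\ge(l_+-l_-)k$, one of the two functions, which we call $\psi$, satisfies
\[
\int_A\psi\ge c(l_+-l_-)r^{3-\alpha}.
\]
On $\Cr\cap\D$, the function $V\psi$ is nonnegative near $X_0$ and bounded elsewhere. Using the integral equation twice, we get on $B_r$
\[
\psi^{\rm in}\ge cr^{-2}\G(\one_{A'}\psi)-C_\mu\ge cr^{-4}\G\big(\one_{A'}\G(\one_A\psi)\big)-C_\mu .
\]
Let $X\in B_r$ and $Y\in A$. Then $Y\in J^-(X)$, and every point on both the past light cone of $X$ and the future light cone of $Y$ satisfies
\[
t_Y\le t\le\tfrac12(t_X+t_Y+|x-y|)\le T_0-2r .
\]
So the factor $\one_{A'}$ can be dropped, and \eqref{eq:kernels} gives $\psi^{\rm in}\ge cr^{-4}\int_A\psi-C_\mu$.

Suppose that $l_+>l_-$. For small $r$ we obtain $\psi^{\rm in}\ge c(l_+-l_-)k^{\rm in}$ on $B_r$. By \eqref{eq:comparison}, $\psi\ge c(l_+-l_-)k$ on $B_r$. But the lower limit of $\psi/k$ at $X_0$ equals $\mu$, which was arbitrary. This is a contradiction.
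\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
\emph{Step 1 (The profile):}
By Lemma \ref{lem:harnack}, $\nabla u/u_t$ extends continuously to $\Sigma$ near $X_1$. So $\nabla T^{(R)}$ converges uniformly, $T$ is $C^1$ near $x_1$, and $\nabla u/u_t\to-\nabla T$ at $\Sigma$.

Let $z_j\to z$ be points of $\R^3$ near $x_1$, let $r_j\downarrow0$, and put
\[
U_j(t,y)=r_j^\alpha\,u\big(T(z_j)+r_jt,\ z_j+r_jy\big),\qquad\mathbf v=\nabla T(z),\qquad\ell=\mathbf v\cdot y-t .
\]
By \eqref{eq:basic} and \eqref{eq:rates}, the $U_j$ are locally uniformly Lipschitz and semiconvex on $\{\ell>0\}$. Any limit $U$ solves the equation and satisfies $\nabla U=-\mathbf vU_t$. Thus $U$ is a function of $\ell$ with
\[
(1-|\mathbf v|^2)U''=U^p,\qquad U\approx\ell^{-\alpha},\qquad|U'|\lesssim\ell^{-\alpha-1}.
\]
The energy of this ODE vanishes, as one sees by letting $\ell\to\infty$. So $U=c_p(1-|\mathbf v|^2)^{1/(p-1)}\ell^{-\alpha}$. By semiconvexity the gradients converge as well. Since the sequences were arbitrary, \eqref{eq:regular} holds uniformly near $x_1$.

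\emph{Step 2 (Smoothness):}
Let $u$ be smooth. Decrease $\eta$ so that $\{u\le R_0\}\cap\Omega$ lies in a compact subset of $\D$. We claim that $|\partial^iu|\lesssim\ub^{1+i/\alpha}$ on $\Omega$ for all $i$. This is known for $i\le1$. For $i\ge2$, the induction hypothesis gives
\[
(\Box-V)\partial^iu=O(\ub^{p+i/\alpha}).
\]
Take $\gamma=1+i/\alpha>q$ and $b=\frac2{p+1}$ in \eqref{eq:barrier}. The bracket is positive and $q<p$, so $(\Box-V)\Phi(u)\ge c\,\ub^{p+i/\alpha}-C$. By \eqref{eq:comparison}, $|\partial^iu|\lesssim\Phi(u)+k$, which proves the claim. Hence $U_j\to U$ in $C^\infty_{\rm loc}$.

We now use \cite[Theorems 1.2 and 1.5]{KL}, with time reversed. They provide $s_0$ and $\epsilon_*>0$ with the following property. If smooth data on $\{t=-1,\ |x|<6\}$ are $\epsilon_*$-close in $H^{s_0+2}\times H^{s_0+1}$ to those of $c_p(-t)^{-\alpha}$, then within $\{|x|<3(1-t)\}$ the solution exists up to a spacelike graph of class $H^s$ for every $s$, on which it has ODE type blow-up. Take $z_j=x_1$. After a Lorentz transformation this applies to $U_j$ for large $j$. By uniqueness the graph is the rescaled $\Sigma$, so $T$ is smooth near $x_1$.
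\end{proof}

\section{Instability: Proof of Theorem \ref{thm:dichotomy}}\label{sec:instability}

In this section $X_1$ is a first point. Multiplying $g$ by a constant, we assume that $g\ge2$ on a neighbourhood of $J^-(X_1+e_0)$ in $\R^{1+3}$. Section \ref{sec:tangent} settles the case where $u\ge0$ near $X_1$. Sections \ref{sec:hessian} and \ref{sec:negative} reduce the general case to it.

\subsection{The tangent line inequality}\label{sec:tangent}

Let
\[
\Dr v=\Sh_\rho v-v+\rho\,\partial_tv=\int_0^\rho(\partial_tv-\Sh_s\partial_tv)\dd s .
\]

\begin{lemma}\label{lem:tangent}
There are $C,\rho_0>0$ with the following property. If $\rho,\delta\in(0,\rho_0]$ and $X_1-\rho e_0\in\D_\delta$, then for some $\eta>0$ and some constant $C_{\rho,\delta}$,
\begin{equation}\label{eq:tangent}
\rho u_t\ge(\delta-C\rho^2)k+\Res\Dr\G F+u-C_{\rho,\delta}\qquad\text{on }\D\cap I^-(X_1+\eta e_0).
\end{equation}
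\end{lemma}

\begin{proof}
Let $w$ be the free wave on $\R^{1+3}$ with data $(\phi_0,\phi_1)$. Extend $u_\delta$ by $w+\delta g$ to $t<0$, and put $U=\Sh_\rho u_\delta$. For small $\eta$, the function $U$ is defined and bounded on $I^-(X_1+\eta e_0)$. Since $u_\delta\ge u$, we have $f(u_\delta)\ge(u_\delta)_+^p+F$. Therefore
\begin{align*}
U&\ge\Sh_\rho w+2\delta+\G(\one_{t\ge\rho}U_+^p)+\Sh_\rho\G F,\\
u&=w+\G(u_+^p)+\G F,\\
u_t&=w_t+\W(t)(\phi_0)_+^p+\G(Vu_t)+\partial_t\G F .
\end{align*}
For $t\le\rho$ we have $U=\phi_0+O(\rho+\delta)$. As $(\phi_0)_+^p$ is locally Lipschitz, it follows that
\[
\G(\one_{t<\rho}U_+^p)=\rho\,\W(t)(\phi_0)_+^p+O(\rho^2+\rho\delta).
\]
Moreover $\Dr w=O(\rho^2)$, and $U_+^p-u_+^p\ge V(U-u)$ by convexity. So, for small $\rho_0$, the function $Z=U-u+\rho u_t$ satisfies
\[
Z\ge\delta-C\rho^2+\Dr\G F+\G(VZ).
\]
Now apply \eqref{eq:comparison}.
\end{proof}

\begin{cor}\label{cor:room}
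Assume that $p>2$, or that $p>1$ and $u>0$ on $\D$. Suppose that $u\ge0$ near $X_1$. There is a constant $C_*$ such that, if $X_1-\rho e_0\in\D_\delta$ for one pair $\rho,\delta\in(0,\rho_0]$ with $\delta\ge C_*\rho^2$, then $X_1$ is regular.
\end{cor}

\begin{proof}
For a small fixed $\eta_0$, $u$ is bounded below on $\D\cap I^-(X_1+\eta_0e_0)$, and $F$ is bounded there with two derivatives. Thus $\partial_t\G F=\W(t)F(0)+\G F_t$ vanishes at $t=0$ and is Lipschitz in $t$. Hence $\Dr\G F=O(\rho^2)$. For large $C_*$, \eqref{eq:tangent} gives \eqref{eq:monotone}, and Proposition \ref{prop:regular} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}(b)]
Let $X=(T(x),x)$. By Lemma \ref{lem:first}, there is a first point $X_1\in J^-(X)$ which is not regular. By Corollary \ref{cor:room}, $X_1-\rho e_0\notin\D_{C_*\rho^2}$ for all small $\rho$. As $\D_{C_*\rho^2}$ is a past set, it does not contain $X-\rho e_0$ either. That is, $T_{C_*\rho^2}(x)\le T(x)-\rho$.
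\end{proof}

\subsection{A Hessian bound for solutions that change sign}\label{sec:hessian}

\begin{lemma}\label{lem:hessian}
Let $p>2$, and let $\Omega\subset\D$ be a bounded past set on which $u\ge-M$. There is a constant $\Lambda>0$ such that $K=\Res_{V+\Lambda}1$ satisfies
\[
u_{EE}\ge-CK\qquad\text{on }\Omega,\quad\text{for all }|E|=1 .
\]
\end{lemma}

\begin{proof}
For $\lambda>0$ let $\G_\lambda=\Res_\lambda\G=\sum_{j\ge0}\lambda^j\G^{j+1}$, the Duhamel operator of $\Box-\lambda$.

\emph{Step 1 (The concave part):}
Put $a=f''(u)u_E^2\one_{u\ge1}\ge0$ and $e=u_E^2\one_{u<1}$, so that $f''(u)u_E^2\ge a-C_1e$. At points where $u<1$ we have $\G(u_+^p)\lesssim1$, by Lemma \ref{lem:k}. At such points the Cauchy--Schwarz inequality gives
\[
\big|\G(f'(u)u_E\one_{u\ge1})\big|^2\lesssim\G(u_+^p)\,\G a\lesssim\G a,\qquad\big|\G(f'(u)u_E\one_{u<1})\big|^2\lesssim\G e .
\]
Since $u_E=\G(f'(u)u_E)+O(1)$, we get $e\le C_2(1+\G a+\G e)$ on $\Omega$. Hence $e\le C+C_2\G_{C_2}a$. The resolvent identity reads $(\lambda-C_2)\G_\lambda\G_{C_2}=\G_\lambda-\G_{C_2}$. With $\lambda=C_2+C_1C_2$ it gives $C_1\G_\lambda e\le C+\G_\lambda a$, and so
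\begin{equation}\label{eq:absorb}
\G_\lambda\big(f''(u)u_E^2\big)\ge-C .
\end{equation}

\emph{Step 2 (The commutator):}
Write $E=(E^0,E')$ and $\xi=E^0t-E'\cdot x$, so that $\Box(\xi v)=\xi\Box v+2v_E$. The operator $P=\Box-f'(u)$ satisfies
\begin{gather*}
Pu=-(p-1)f(u),\qquad Pu_{EE}=f''(u)u_E^2,\qquad P(\xi u_E)=2u_{EE},\\
P(\xi^2u)=4\xi u_E+2\xi_Eu-(p-1)\xi^2f(u).
\end{gather*}
For a constant $A$, let
\[
J=u_{EE}+\tfrac\lambda2\,\xi u_E-\big(A-\tfrac{\lambda^2}8\xi^2\big)u .
\]
The identities above give
\[
(P-\lambda)J=f''(u)u_E^2+\tfrac{\lambda^2}4\xi_Eu+\big(A-\tfrac{\lambda^2}8\xi^2\big)\big((p-1)f(u)+\lambda u\big).
\]
Fix $A$ large. Since $u\ge-M$, the sum of the last two terms is then bounded below. By \eqref{eq:absorb},
\[
J\ge-C+\G_\lambda(f'(u)J).
\]
Put $\Lambda=\lambda+pM^{p-1}$, so that $V+\Lambda\ge f'(u)+\lambda$. Then $K\ge1+\G_\lambda(f'(u)K)$, and iteration as in \eqref{eq:comparison} gives $J\ge-CK$. Finally, $|u_E|\lesssim K$ by \eqref{eq:comparison}, and $u\ge-M$. Hence $u_{EE}\ge-CK$.
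\end{proof}

\subsection{Removing the negative part}\label{sec:negative}

A priori, $K$ may be much larger than $k$. We show that a linear bound on the loss of lifespan prevents this.

\begin{prop}\label{prop:diverge}
Let $p>2$, and let $u\ge-M$ on $\D\cap I^-(X_1+\eta e_0)$ for some $\eta>0$. Suppose that, for some $c_0>0$,
\begin{equation}\label{eq:room}
X_1-\sigma e_0\in\D_{c_0\sigma}\qquad\text{for all small }\sigma>0 .
\end{equation}
Then $u(X)\to+\infty$ as $X\to X_1$ in $\D$.
\end{prop}

\begin{proof}
We may assume that $X_1=(t_1,0)$. Let $d=t_1-t-|x|$, and let $\Omega_\sigma=I^-(X_1-\sigma e_0)=\{d>\sigma\}$. Let $K$ be given by Lemma \ref{lem:hessian} on $\Omega_0$, and write
\[
K^\circ=K-1=\G H,\qquad H=(V+\Lambda)K\ge0 .
\]
Since $X_1$ is a first point, $H$ is bounded on $\Omega_0\cap\{t\le t_1-h\}$ for each $h>0$. Splitting $H$ at $t=t_1-h$ and using \eqref{eq:tail}, we get $\G K\le C_h+h\,\I K^\circ$. As $K=k+\Lambda\Res\G K$, it follows that
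\begin{equation}\label{eq:Kk}
K\le C_hk+\Lambda h\,\Res\I K^\circ\qquad\text{on }\Omega_0,\quad\text{for every }h\in(0,t_1).
\end{equation}

\emph{Step 1 (A family of norms):}
Let $\mathcal K_\sigma$ be the set of Borel functions $y$ on $\Omega_\sigma$ with
\[
0\le y\le d^{-\alpha},\qquad\G(y^p)\le y .
\]
This set is convex and contains small positive constants. So
\[
\|v\|_\sigma=\inf\{b>0:\ |v|\le by\text{ on }\Omega_\sigma\text{ for some }y\in\mathcal K_\sigma\}
\]
satisfies the triangle inequality and is controlled by the supremum norm. It is nonincreasing in $\sigma$. Moreover $\Sh_s$ maps $\mathcal K_{\sigma+s}$ into $\mathcal K_\sigma$, so $\|\Sh_sv\|_\sigma\le\|v\|_{\sigma+s}$. We claim that, for $0<\sigma<t_1$,
\begin{equation}\label{eq:norms}
\|k\|_\sigma\lesssim\sigma^{-1},\qquad\|\Res v\|_\sigma\lesssim\sigma^{-1}\|v\|_\sigma .
\end{equation}
The second bound follows from the first and \eqref{eq:Ry}. It suffices to prove the first for small $\sigma$.

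By \eqref{eq:room} and Lemma \ref{lem:order}(a), $\Omega_{\sigma/2}\subset\D_\eps$ for $0\le\eps\le c_0\sigma/2$. These solutions are uniformly bounded near $t=0$. For $Y\in\Omega_\sigma$ away from $t=0$, Lemma \ref{lem:order}(b) shows that $u_{c_0\sigma/2}\ge u_{c_0\sigma/4}(Y)$ on a ball of radius $c\sigma$ around $Y$. Lemma \ref{lem:test} then gives $u_{c_0\sigma/4}\le C\sigma^{-\alpha}$ on $\Omega_\sigma$. Applying this with larger values of $\sigma$ and using monotonicity in $\eps$, we get $u_{c_0\sigma/4}\le Cd^{-\alpha}$ on $\Omega_\sigma$.

Let $y=u_{c_0\sigma/4}-u\ge0$. We have $f(u+y)-f(u)\ge\max(Vy,2^{1-p}y^p)$, and therefore
\[
y\ge\tfrac{c_0\sigma}4+\G(Vy),\qquad y\ge2^{1-p}\G(y^p).
\]
The first inequality gives $k\lesssim y/\sigma$. The second, with $y\lesssim d^{-\alpha}$, gives $y/C\in\mathcal K_\sigma$. This proves \eqref{eq:norms}.

\emph{Step 2 (A first bound on $K$):}
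As $0<\alpha<2$, we can fix $\nu\in(0,1)$ such that $\beta\coloneqq\alpha+\nu-1\in(0,1)$. Let $B(\sigma)=\int_\sigma^{t_1}\|K\|_s\dd s$. The map $s\mapsto\Sh_sK^\circ$ is continuous in the supremum norm on $\Omega_\sigma$, so the triangle inequality gives $\|\I K^\circ\|_\sigma\le B(\sigma)$. By \eqref{eq:Kk} and \eqref{eq:norms},
\[
\sigma\|K\|_\sigma\le C_h+ChB(\sigma),
\]
with $C$ independent of $h$. Choose $h$ with $Ch\le\nu$. Gr\"onwall's inequality gives $B(\sigma)\lesssim\sigma^{-\nu}$, and hence $\|K\|_\sigma\lesssim\sigma^{-1-\nu}$.

Thus $\Sh_sK^\circ\lesssim s^{-1-\nu}y_s$ on $\Omega_0$, where $0\le y_s\le(d+s)^{-\alpha}$ and $\G(y_s^p)\le y_s$. By \eqref{eq:Ry}, the function $\Psi=\I^2K^\circ=\int_0^{t_1}s\,\Sh_sK^\circ\dd s$ satisfies
\begin{equation}\label{eq:Psi}
\Res\Psi\lesssim\int_0^{t_1}s^{-\nu}\big((d+s)^{-\alpha}+k\big)\dd s\lesssim k+d^{-\beta}.
\end{equation}

\emph{Step 3 (Monotonicity in the cone):}
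Integrating $u_{tt}\ge-CK$ in time, we find
\begin{equation}\label{eq:almost}
(u_t)_-\lesssim1+\I K^\circ,\qquad\Sh_s\ub\lesssim\ub+\Psi\quad(s\ge0).
\end{equation}
Let $h,h'>0$ be new small parameters. Let $\chi(t)$ be smooth and nondecreasing, with $\chi=0$ for $t\le t_1-h$ and $\chi=1$ for $t\ge t_1-h/2$. Put $\zeta=\int_0^t\chi$, so that $0\le\zeta\le h$ on $\Omega_0$ and $\G\chi'=\zeta$. The formula for $\Box(\zeta u)$ and the bound $u\ge-M$ give
\[
2\G(\chi u_t)=\zeta u-\G(\zeta f(u))-\G(\chi'u)\le Ch\ub .
\]
Next, split $H$ at $t=t_1-h'$. Using $\G\chi\le h^2$ for the early part and \eqref{eq:tail} for the late part, we get
\[
\G(\chi\,\I K^\circ)\le C_{h'}h^2+h'\Psi .
\]
Now write $|u_t|=u_t+2(u_t)_-$, and use \eqref{eq:almost} and $\Sh_s\Psi\le\Psi$. For all $s\ge0$ we obtain
\[
\Sh_s\G(\chi|u_t|)\le C\big(h+h'+C_{h'}h^2\big)(\ub+\Psi),
\]
with $C$ independent of $h$ and $h'$. Given $\mu>0$, choose first $h'$ and then $h$ so that the coefficient is at most $\mu$. Decompose
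\[
\partial_t\G F=\big[\W(t)F(0)+\G((1-\chi)F_t)\big]+\G(\chi F_t).
\]
The bracket vanishes at $t=0$ and is Lipschitz in $t$, with a constant depending on $h$. In the last term $|F_t|\le pM^{p-1}|u_t|$. By Lemma \ref{lem:k} and \eqref{eq:Psi},
\[
\Res\Dr\G F\ge-C_h\rho^2k-C\mu\rho\,(k+d^{-\beta}),
\]
with $C$ independent of $\mu$. Insert this into \eqref{eq:tangent} with $\delta=c_0\rho$. Fixing first $\mu$ and then $\rho$ small, we conclude that
\begin{equation}\label{eq:weakmono}
k\lesssim u_t+Cd^{-\beta}\qquad\text{on }\Omega_0 .
\end{equation}

\emph{Step 4 (The sharp bound on $K$):}
Since $\beta<1$, integrating \eqref{eq:weakmono} in time gives
\begin{equation}\label{eq:Ik}
\I k\lesssim\ub,\qquad\Sh_s\ub\le\ub+C\quad(s\ge0).
\end{equation}
So $\Res\I k\lesssim k$, by Lemma \ref{lem:k}. Let $A_\sigma=\sup_{\Omega_\sigma}K/k$, which is finite for $\sigma>0$. Applying \eqref{eq:Kk} with a new $h$, we get $A_\sigma\le C_h+ChA_\sigma$, with $C$ independent of $h$ and $\sigma$. Taking $h$ small gives $K\lesssim k$ on $\Omega_0$. Hence $u_{EE}\ge-Ck$ on $\Omega_0$.

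\emph{Step 5 (Conclusion):}
Let $Y=(t,r\omega)\in\Omega_0$ with $r>0$, and let $L,\Lb$ be the null pair associated with $\omega$. By \eqref{eq:null}, \eqref{eq:weakmono} and Step 4, we have $L\Lb u\ge-2C_1u_t-Cd^{-\beta}$ for some $C_1>0$. So $A=\Lb u+C_1\ub$ satisfies
\[
LA+C_1A\ge-Cd^{-\beta}.
\]
On the backward ray $(t-s,(r-s)\omega)$ we have $d\ge2\min(s,r)$. Integrating along it gives
\[
\Lb\ub+C_1\ub\ge-Cr^{-\beta}\qquad\text{at }Y.
\]
We integrate this inequality along the incoming ray from $Y$ to the axis. As $\beta<1$, the result is $\ub(t,r\omega)\lesssim\ub(t+r,0)$.

By \eqref{eq:continuation}, $u$ is unbounded on $\Omega_0$, and hence on the axis. By Lemma \ref{lem:k}, so is $\G(u_+^p)$. The second bound in \eqref{eq:Ik} extends by continuity to the lateral boundary of $\Omega_0$. It gives, for all $\sigma>0$,
\[
\G(u_+^p)(t_1-\sigma,0)\lesssim1+\int_0^{t_1}s\int u_+^p(t_1-s,s\omega)\dd\omega\dd s .
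\]
The last integral is therefore infinite. By Fatou's lemma, $\G(u_+^p)(X)\to\infty$ as $X\to X_1$ in $\D$. Since $u=\G(u_+^p)+O(1)$ on $\D\cap I^-(X_1+\eta e_0)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}(a)]
Let $X=(T(x),x)$, and suppose that both alternatives fail. Then $T_{\eps'}(x)\ge T(x)$ for some $\eps'\ne0$. By the symmetry $(u,\eps)\mapsto(-u,-\eps)$, we may assume that $\eps'<0$. Lemma \ref{lem:order}(c) gives $X\in\D_{\eps'/2}$. Hence $u\ge u_{\eps'/2}\ge-M$ on $\D\cap I^-(X+\eta e_0)$, for some $M$ and $\eta>0$.

Since the second alternative fails, there is $c_0>0$ such that $X-\sigma e_0\in\D_{c_0\sigma}$ for all small $\sigma$. Both properties pass to a first point $X_1\in J^-(X)$. By Proposition \ref{prop:diverge}, $u\ge0$ near $X_1$. Corollary \ref{cor:room}, with $\delta=c_0\rho$ and $\rho$ small, shows that $X_1$ is regular. By Lemma \ref{lem:first} so is $X$, contrary to $x\in\Z$.
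\end{proof}

\section{Genericity: Proof of Theorems \ref{thm:generic} and \ref{thm:positive}}\label{sec:generic}

We first show that regular points persist under perturbation. The theorems then follow from Theorem \ref{thm:dichotomy} by measure theory.

\subsection{Stability of regular points}

\begin{lemma}\label{lem:stable}
Let $X_0=(T_0,x_0)$ be regular. If $p$ is an odd integer or $u>0$ on $\D$, then $T$ is smooth near $x_0$. If $p>2$, there are neighbourhoods of $x_0$ and of the data in $C^\infty\times C^\infty$ on which the blow-up time is finite and all boundary points are regular, with the same sign as $X_0$.
\end{lemma}

\begin{proof}
We may assume that the sign is $+$. With $\Cr$ as in \eqref{eq:Cr} and $w$ the free wave of $u$, define on $\overline{\Cr}\cap\{t\ge T_0-r\}$
\[
u^{\rm in}=w+\G\big(\one_{t\le T_0-r}f(u)\big),\qquad v^{\rm in}=w_t+\W(t)f(\phi_0)+\G\big(\one_{t\le T_0-r}f'(u)u_t\big).
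\]
By \eqref{eq:regular} and \eqref{eq:nontangential}, both integrands are bounded below uniformly in $r$, and both are $\gtrsim r^{-\alpha-2}$ where $2r\le T_0-t\le3r$. So $u^{\rm in},v^{\rm in}\ge cr^{-\alpha}-C$. Fix $r$ such that both exceed $2$. They only involve $u$ on a compact subset of $\D$, so they exceed $1$ for all nearby data.

Let $\tilde u$ be the solution with such data. On $\Cr\cap\tilde\D\cap\{t\ge T_0-r\}$, \eqref{eq:comparison} gives first $\tilde u\ge1$. It then gives $\tilde u_t\gtrsim\tilde k$, because the incoming part of $\tilde k$ is bounded. Thus every first point of $\tilde\Sigma$ in $\Cr$ satisfies \eqref{eq:monotone}. For $\tilde u=u$, Proposition \ref{prop:regular} gives the claim about smoothness. For $p>2$, Proposition \ref{prop:regular} and Lemma \ref{lem:first} show that all points of $\tilde\Sigma\cap\Cr$ are regular, with sign $+$.

We claim that $\tilde T(x_0)<T_0+\kappa r/2$ for all sufficiently close data. Otherwise, a sequence of data converging to $(\phi_0,\phi_1)$ would give solutions which exist and are positive in a fixed ball around $X_0$. By Lemma \ref{lem:test} and Fatou's lemma, $u^p$ would be integrable near $X_0$ in $\D$. This contradicts $u^p\approx\tau^{-\alpha-2}$. As $\tilde T$ is $1$-Lipschitz, its graph over $\{|x-x_0|<\kappa r/4\}$ lies in $\Cr$, which completes the proof.
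\end{proof}

\subsection{General solutions}\label{sec:measure}

We now return to dimension $n\le3$.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
(a) Fix $x$. By Lemma \ref{lem:order}(a), $T_\eps(x)\ge\min(T_{\eps_1}(x),T_{\eps_2}(x))$ whenever $\eps_1<\eps<\eps_2$. So $\eps\mapsto T_\eps(x)\in(0,\infty]$ is monotone on each of at most two intervals which cover $\R$. By Lebesgue's theorem, it has a finite derivative at almost every $\eps$ at which it is finite. It has at most one strict global maximum. Theorem \ref{thm:dichotomy}(a), applied to the data of $u_\eps$, shows that $\{\eps:x\in\Z_\eps\}$ is a null set.

The set $\{(\eps,x):x\in\Z_\eps\}$ is Borel, by Lemma \ref{lem:stable} and the lower semicontinuity of $T_\eps(x)$. Fubini's theorem gives (a).

(b) Each of the three spaces is a Fr\'echet space which embeds continuously in $C^\infty\times C^\infty$ and contains the data of an admissible $g$. By (a), the data with $|\Z|=0$ are dense. Let $\mathcal O_j$ be the set of data for which
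\[
\big|\{x\in\Z:\ |x|\le j,\ T(x)\le j\}\big|<1/j .
\]
It suffices to show that every datum with $|\Z|=0$ is an interior point of $\mathcal O_j$.

If $T\equiv\infty$, then nearby data have blow-up time larger than $j$ on $\{|x|\le j\}$. Otherwise, choose an open set $O\supset\Z$ with $|O|<1/j$. Cover the compact set $\{|x|\le j\}\setminus O$ by finitely many of the neighbourhoods in Lemma \ref{lem:stable}. For nearby data, all boundary points over this set are regular. In both cases the nearby data lie in $\mathcal O_j$.

(c) This is contained in Lemma \ref{lem:stable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scc}]
If $|\Z|=0$, the regular points are dense in $\Sigma$. Near each of them $\Sigma$ is spacelike, and $|u|^p\approx\tau^{-\alpha-2}$ is not integrable.
\end{proof}

\subsection{Positive solutions}

We need an elementary lemma of Sard--Dubovitski\u{\i} type. See \cite{HKK} for general results of this kind.

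\begin{lemma}\label{lem:sard}
Let $A\subset\R^{1+n}$ be compact, and let $e:A\to\R$ satisfy $|e(X)-e(Y)|\le C|X-Y|^2$. Then $\Hm^{n-1}(e^{-1}(\eps))=0$ for almost every $\eps$. Moreover, $\Hm^n(e^{-1}(\eps))=0$ for all $\eps$ outside a set of Hausdorff dimension at most $1/2$.
\end{lemma}

\begin{proof}
Consider the grid of half-open dyadic cubes of side $r$. Let $N_r(\eps)$ be the number of cubes which meet $e^{-1}(\eps)$. Let $o_r(X)$ be the oscillation of $e$ on the part of $A$ in the cube containing $X$, or zero if this part is empty. Then
\[
\int r^{n-1}N_r(\eps)\dd\eps\le\int r^{-2}o_r(X)\dd X .
\]
The integrand on the right is bounded, has bounded support, and tends to zero outside $A$.

Let $X$ be a density point of $A$, and fix an integer $N$. For small $r$, any two points of $A$ in the cube containing $X$ are joined by a chain in $A$ with $N$ steps of length $O(r/N)$. So $o_r(X)\lesssim r^2/N$, and the integrand tends to zero at $X$ as well. By dominated convergence and Fatou's lemma, $\liminf_{r\to0}r^{n-1}N_r(\eps)=0$ for almost every $\eps$. This proves the first claim.

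If $\Hm^n(e^{-1}(\eps))>0$, there is an integer $i$ such that $N_r(\eps)\ge r^{-n}/i$ for all $r\le1/i$. Values of $\eps$ which differ by more than $C'r^2$ use disjoint families of cubes, and only $O(r^{-n-1})$ cubes meet $A$. For fixed $i$, the values in question are therefore covered by $O(1/r)$ intervals of length $r^2$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $\eps>0$. If a point $X\in\Sigma$ belonged to $\D_\eps$, then $0\le u\le u_\eps$ would be bounded on $I^-(X)$, contrary to \eqref{eq:continuation}. So $\D_\eps\subset\D$, and $u_\eps\ge\eps g>0$ on $\D_\eps$. Lemma \ref{lem:stable} gives the claim about smoothness.

For $j\in\mathbb N$, let $\mathcal A_j$ be the set of pairs $(\eps,X)$ with $\eps>0$, $X\in\Sigma_\eps\cap\{t\ge1/j\}$ and
\[
X-\rho e_0\notin\D_{\eps+j\rho^2}\qquad\text{for all }0<\rho\le1/j .
\]
By Theorem \ref{thm:dichotomy}(b) and Lemma \ref{lem:order}(a), if $X\in\Sigma_\eps$ is not regular then $(\eps,X)$ lies in some $\mathcal A_j$.

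Let $(\eps,X),(\eps',X')\in\mathcal A_j$ and $2|X-X'|<\rho\le1/j$. Then
\[
X-\rho e_0\in I^-(X)\cap I^-(X')\subset\D_\eps\cap\D_{\eps'} .
\]
By Lemma \ref{lem:order}(a), this forces $\eps'<\eps+j\rho^2$. By symmetry, $|\eps-\eps'|\le4j|X-X'|^2$.

Cover $\R^{1+n}$ by countably many balls of diameter less than $1/(2j)$. Over each ball, $\mathcal A_j$ is the graph of a function $\eps=e(X)$. Its continuous extension to the closure of its domain satisfies the hypothesis of Lemma \ref{lem:sard}. Every $\Z_\eps$ is covered by the projections to $\R^n$ of the level sets $e^{-1}(\eps)$ of these countably many functions. The remaining two claims follow from the lemma.
\end{proof}

\end{document}
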